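\documentclass{amsart}
\usepackage{amsthm,amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{thm*}{Theorem}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{define}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\Cr}{C^*_{\bf red}}
\newcommand{\Cm}{C^*_{\bf max}}
\newcommand{\dep}{\mathrm{dep}}

\begin{document}
\title[Assembly and the trivial representation]{Assembly and the trivial representation:\\ the universal part of the strong Novikov property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
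We prove that every finite group $F$ is a retract of a countable group $G$ for which any two representations of $F$ of equal dimension define the same class in $K_0(\Cr(G))$. The same $G$ works for every $L^p$ group algebra with $1<p<\infty$, and for every Brown--Guentner completion with finite exponent. In particular, the reduced higher index does not determine the ordinary index on the quotient orbifold. This answers questions of Weinberger and Yu. Combining the result with OpenAI's counterexample in degree two, we determine the part of the reduced strong Novikov property that holds for all groups: it consists of Atiyah's $L^2$-index theorem and Lusztig's theorem on products of degree one classes, and nothing else.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{DG}, Deeley and Goffeng approach Novikov type properties through Chern characters. One chooses a completion of the group algebra that has the same $K$-theory as a given $C^*$-completion, and asks which cocycles extend to it. Each cocycle that extends detects a part of the domain of the assembly map. They carry this out for homomorphisms between groups in two large classes, and they point to torsion as a case that is not understood. The present paper treats the absolute question underlying their method. Which classes are detected by the reduced group $C^*$-algebra \emph{without any hypothesis on the group}?

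The relevant cocycles are of three kinds. The canonical trace and the products of $1$-cocycles always extend; the corresponding index theorems are due to Atiyah \cite{At} and Lusztig \cite{Lus}. Next come the other group cocycles, and a recent example of OpenAI \cite{OA1} shows that these can fail already in degree two. Finally there are the cocycles attached to non-trivial elements of finite order.

The simplest invariant that sees torsion is the trivial representation. Applied to a higher index, it gives the Fredholm index on the quotient orbifold. It is continuous on the maximal $C^*$-algebra of every group. Weinberger and Yu \cite[Theorem 2.3]{WY} used this to obtain unconditional lower bounds for maximal $K$-theory, and they left open whether the same bounds hold in the reduced algebra. We show that they do not. In general, the only invariant of a representation of a finite subgroup that reduced $K$-theory retains is its dimension.

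\subsection{Main results}

A representation of a finite subgroup $F\subseteq G$ defines a class in $K_0(\C[F])=R(F)$, and hence in the $K$-theory of any completion of $\C[G]$. We write $F^s(G)$ for the completion in the operator norm on $\ell^s(G)$, so that $F^2(G)=\Cr(G)$. We write $C^*_{\ell^q}(G)$ for the Brown--Guentner completion \cite{BG}. These algebras interpolate between $\Cr(G)$, at $q=2$, and $\Cm(G)$, at $q=\infty$.

\begin{thm*}[See Theorem \ref{finite} on page \pageref{finite}]
\label{intro1}
Every finite group $F$ is a retract of a countable group $G$ with the following property. Any two representations of $F$ of the same dimension have the same class in $K_0(\cA)$ whenever $\cA$ is one of
$$\Cr(G),\qquad F^s(G)\ \ (1<s<\infty),\qquad C^*_{\ell^q}(G)\ \ (2\leq q<\infty).$$
For any single one of these completions, $G$ can be taken finitely generated.
\end{thm*}

The range of exponents is optimal. Since $F$ is a retract of $G$, the group $R(F)$ is a direct summand of both $K_0(\ell^1(G))$ and $K_0(\Cm(G))$. Theorem \ref{intro1} has the following concrete consequences, proved in Corollary \ref{consequences}.
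\begin{itemize}
\item There is a finitely generated group with an involution $g$ such that $ugu^*=-g$ for a unitary $u$ in the reduced $C^*$-algebra.
\item There is a group $G$ such that assembly fails to be rationally injective for \emph{every} countable group containing $G$, and for each of the $C^*$-completions above.
\item The reduced forms of both statements in \cite[Theorem 2.3]{WY} are false.
\end{itemize}

To state the second result, let $\cK_*(\Gamma):=K_*^\Gamma(\underline{E}\Gamma)\otimes\C$, and let $\mu$ denote the complexified reduced assembly map. The $L^2$-index and Lusztig's invariants together form a map
$$\lambda:\cK_*(\Gamma)\to\textstyle\bigwedge^*H_1(\Gamma;\C),$$
which is defined in Subsection \ref{assembly}.

\begin{thm*}[See Theorem \ref{universal} on page \pageref{universal}]
\label{intro2}
Every countable group $\Gamma$ admits an embedding $\iota:\Gamma\to G$ into a countable group such that $\iota_*:\cK_*(\Gamma)\to\cK_*(G)$ is injective and
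$$\ker(\mu\circ\iota_*)=\ker\lambda.$$
\end{thm*}

Thus every class not protected by the theorems of Atiyah and Lusztig can be made to die in reduced $K$-theory while it survives in equivariant $K$-homology, and this can be done for all such classes at once. It follows that every countable group embeds in a group whose assembly map has rank one (Corollary \ref{rankone}).

Theorem \ref{intro1} is independent of \cite{OA1}. Theorem \ref{intro2} uses the main theorem of \cite{OA1} for the classes supported at the identity. We make no claim about finite presentability. The maximal strong Novikov conjecture is not affected, since the classes killed in Theorem \ref{intro1} survive in the maximal algebra.

\subsection{Context in the counterexamples to the Baum--Connes conjecture}

Groups containing expanders were introduced by Gromov \cite{Gro}, and a graphical small cancellation construction was given by Osajda \cite{Os}. They yield counterexamples with coefficients \cite{HLS}. Counterexamples without coefficients were found in \cite{OA1,OA3}.

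The closest earlier work is \cite{OA1}, which kills the Bott class of a subgroup $\Z^2$ of a torsion-free group. We take the following architecture from that paper. A single infinite layered expander serves as the relator. The Cayley graph is split into a forest and disjoint parts of translates of the relator. A $K$-theory class is cancelled by shifting it along the layers. That example does not touch the trivial representation, which agrees with the canonical trace on the image of assembly for a torsion-free group. Its class also dies only in one specified overgroup, since homology classes can be killed by enlarging a group.

Our proof has two further ingredients. The first is an identity for finite groups. Suppose that $C$ acts on a finite abelian group $V$, and that all non-trivial characters of $V$ have stabilizer $\ker\chi$ for a character $\chi$ of $C$. Then the class $1-\chi$ in $K_0(\C[V\rtimes C])$ is supported under the projection $|V|^{-1}\sum_{v\in V}v$. This moves $1-\chi$ into arbitrarily small corners without changing its value in the trivial representation.

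The second ingredient is a family of finite groups, one at each coloured vertex of the Cayley graph. Along a copy of the relator they commute and satisfy the relations of a linear code of large distance, as in the semidirect product expanders of \cite{ALW}. Across different copies they are free. The code produces the small corners. The freeness makes the forest negligible on every $\ell^s(G)$ with $1<s<\infty$, and it is this estimate that fails in the trivial representation. It also lets us label the relator at random, with an alphabet of any size.

\subsection{Notation}

Groups are discrete and countable. For $1<r<\infty$, the conjugate exponent is $r'$. The norm of an operator on an $\ell^s$-space is written $\|\cdot\|_s$. For a character $\psi$ of a finite group $C$ we put
$$e_\psi:=|C|^{-1}\sum_{c\in C}\overline{\psi(c)}\,c,$$
and $e_1$ is the projection of the trivial character. Homology has complex coefficients unless others are shown. A path in a graph is \emph{reduced} if it does not backtrack.

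\section{Preliminaries}

This section collects the results that we quote.

\subsection{Completions of the group algebra}

For $1<r\leq2$, let $\cA_r(G)$ be the completion of $\C[G]$ in the norm $\max(\|f\|_r,\|f\|_{r'})$, where $f$ acts by left convolution. An inclusion $H\subseteq G$ induces an isometric map $\cA_r(H)\to\cA_r(G)$, because $\ell^s(G)$ is an $\ell^s$-sum of copies of $\ell^s(H)$. Recall that $C^*_{\ell^q}(G)$ is the completion with respect to the unitary representations in which a dense set of vectors has matrix coefficients in $\ell^q(G)$.

\begin{lemma}
\label{completions}
The identity of $\C[G]$ extends to continuous maps $\cA_r(G)\to F^s(G)$ for $r\leq s\leq r'$, and $\cA_r(G)\to C^*_{\ell^q}(G)$ for $2\leq q\leq r'$.
\end{lemma}

\begin{proof}
The first claim is the Riesz--Thorin theorem. The second is the argument of \cite{CHH}. Let $h=f^*f$, and suppose that $\varphi=\langle\pi(\cdot)\xi,\xi\rangle$ lies in $\ell^{r'}(G)$. Then
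$$\langle\pi(h)^n\xi,\xi\rangle\leq\|\varphi\|_{\ell^{r'}}\|h\|_r^n\quad\text{for all }n.$$
So the spectral measure of $\xi$ is supported in $[0,\|h\|_r]$. If such vectors are dense, then $\|\pi(f)\|^2\leq\|h\|_r\leq\|f\|_{r'}\|f\|_r$.
\end{proof}

\subsection{Assembly and the Chern character}
\label{assembly}

The Chern character of \cite{BC}, see also \cite{Lu}, is a natural isomorphism of $\Z/2$-graded vector spaces
\begin{equation}
\label{chern}
\cK_*(\Gamma)\cong\bigoplus_{(\gamma)}H_*(Z_\Gamma(\gamma)).
\end{equation}
The sum runs over the conjugacy classes of elements of finite order, and $Z_\Gamma(\gamma)$ is the centralizer. The summand $H_*(\Gamma)$ of the identity is the image of $K_*(B\Gamma)\otimes\C$. If $C$ is finite cyclic and $Q$ is torsion-free, then $\cK_*(C\times Q)=R(C)\otimes H_*(Q)$. The summand of $c\in C$ is then $\delta_c\otimes H_*(Q)$, where $\delta_c\in R(C)\otimes\C$ is the indicator function of $c$.

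The functor $\cK_*$ commutes with directed unions, and it has a Mayer--Vietoris sequence for amalgamated free products \cite{Oy}. The map $\mu$ is natural for injective homomorphisms and compatible with external products.

\begin{define}
The map $\lambda$ is the projection of $\cK_*(\Gamma)$ onto $H_*(\Gamma)$, followed by the map $H_*(\Gamma)\to H_*(\Gamma_{\rm ab})=\bigwedge^*H_1(\Gamma)$.
\end{define}

\begin{prop}[\cite{At,Lus,CM}]
\label{lusztig}
If $x\in H_*(G)\subseteq\cK_*(G)$ and $\mu(x)=0$, then $\lambda(x)=0$.
\end{prop}

\begin{proof}
Homomorphisms $\varphi_1,\dots,\varphi_k:G\to\R$ define a trace preserving action $g\mapsto e^{i\sum t_j\varphi_j(g)}g$ of $\R^k$ on $\Cr(G)$. The smooth vectors form a holomorphically closed subalgebra, and the cyclic cocycle of $\varphi_1\cup\dots\cup\varphi_k$ extends to it. By the higher index theorem of \cite{CM}, its pairing with $\mu(x)$ is a non-zero multiple of $\langle\varphi_1\cup\dots\cup\varphi_k,x\rangle$.
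\end{proof}

The next two theorems are used only in Subsection \ref{universalsec}.

\begin{theorem}[{\cite[Theorem 1.1]{OA1}}]
\label{openai}
There are a finitely generated group $G_{\rm inj}$, an embedding $i:\Z^2\to G_{\rm inj}$ and a class $c\in H^2(G_{\rm inj};\Z)$ such that $\langle i^*c,[T^2]\rangle=1$ and $\mu(i_*[T^2])=0$.
\end{theorem}

\begin{theorem}[\cite{KT,Le}]
\label{kt}
To each countable connected simplicial complex $Z$ one can assign a countable torsion-free group $Q_Z$ and a homology equivalence $BQ_Z\to Z$. The assignment is natural for inclusions of connected subcomplexes, and these induce injections of groups.
\end{theorem}

Applying this to the cone on $Z$, we see that $Q_Z$ embeds in a torsion-free acyclic group.

\subsection{Graphical small cancellation}
\label{smallcanc}

Let $T$ be a connected graph with a reduced labelling by a set $S$. Let $\Gamma$ be the group generated by $S$ whose relators are the labels of the closed paths in $T$. A \emph{piece} is a labelled path with two lifts to $T$ that are not related by a label preserving automorphism. The labelling satisfies $Gr'(\nu)$ if every piece on a simple closed path $\gamma$ is shorter than $\nu|\gamma|$. For $\nu\leq1/6$ we use three standard facts.
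\begin{enumerate}
\item[(SC1)] Every label preserving map from $T$ to the Cayley graph of $\Gamma$ is an embedding \cite[Lemma 2.15]{GS}.
\item[(SC2)] Every word that is trivial in $\Gamma$ bounds a \emph{reduced diagram}. This is a possibly singular disc diagram whose faces lift to simple closed paths in $T$, such that the lifts of two faces never agree on a common edge. Its interior arcs are pieces. See \cite[Section 2.3]{GS} and \cite[Lemma 2.13]{Gru}.
\item[(SC3)] A reduced diagram that is neither a vertex nor a single face contains at least two spurs or shells \cite[Theorem 9.4]{MW}. A \emph{spur} is a vertex of degree one. A \emph{shell} is a face whose boundary consists of one subpath of the boundary path, its \emph{outer path}, and at most three interior arcs.
\end{enumerate}

\section{A labelled tower of expanders}
\label{towersec}

In Sections \ref{towersec}--\ref{operatorsec} we fix a finite group $C$, a non-trivial homomorphism $\chi:C\to U(1)$ and an exponent $r\in(1,2]$. We choose a prime $p\equiv1$ modulo $|\chi(C)|$, and a homomorphism $\omega:C\to\F_p^\times$ with $\ker\omega=\ker\chi$.

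Let $0<\delta<1/100$; it will be taken small at the end of Section \ref{operatorsec}. Choose an integer $d>4/\delta^2$ and put
$$I:=(C\sqcup\{+\})\times\{1,\dots,d\},\qquad\Delta:=2|I|,$$
$$N_n:=n^3,\qquad L_n:=\Big\lfloor\frac{\log n}{1000\log\Delta}\Big\rfloor.$$
All levels $n$ satisfy $n\geq n_0$, where $n_0$ is large in terms of the preceding data. In particular, $N_{n+1}\leq(1+\delta)N_n$, $2\leq L_n<n/1000$ and $L_{2n}\leq2L_n$.

\subsection{The graph}

The \emph{base graph} $B$ has as vertices the union of the levels $B_n:=\{n\}\times\{1,\dots,N_n\}$. Each edge is directed and has an \emph{index} in $I$ and a \emph{voltage} in $C$.
\begin{itemize}
\item For each $n$ and each index $(c,i)$ with $c\in C$, we choose a permutation $\sigma$ of $B_n$. We draw the edges $y\to\sigma y$, with voltage $c$.
\item For each $n$ and each index $(+,i)$, we choose a permutation $\sigma$ of $B_{n+1}$. We draw the edges $(n,j)\to\sigma(n+1,j)$ for $j\leq N_n$, with trivial voltage.
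\end{itemize}
For $\tau\in C\sqcup\{+\}$, let $P_{n,\tau}$ be the average over $i$ of the adjacency matrices of the edges of index $(\tau,i)$ that leave $B_n$. Its columns are indexed by $B_{n'}$, where $n'$ is $n$ or $n+1$. Let $J$ be the matrix of the same size with all entries $1/N_{n'}$.

We shall colour the vertices by a map $a:B\to K$. An edge $y\to y'$ of index $i\in I$ is then labelled by
$$(a(y),i,a(y'))\in S:=K\times I\times K.$$
This labelling is reduced, because the edges of one index form a partial bijection. For a subset $Y\subseteq B$, let $T$ be the graph on $Y\times C$ that has an edge $(y,b)\to(y',bc)$ for each edge $y\to y'$ of voltage $c$ between vertices of $Y$. It inherits levels, colours and labels. The group $C$ acts on it by left multiplication.

\begin{prop}
\label{tower}
For all large $n_0$, the permutations, the colouring and the set $Y$ can be chosen so that the following hold.
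\begin{enumerate}
\item[(a)] $\|P_{n,\tau}-J\|_2\leq\delta$ for all $n$ and $\tau$.
\item[(b)] For $y\in Y\cap B_n$, the ball of radius $100L_n$ about $y$ in $B$ is a tree.
\item[(c)] If $y\neq y'$ in $Y$ have levels $n\leq n'$, no reduced word of length $L_n$ labels both a path from $y$ and a path from $y'$.
\item[(d)] $T$ is connected, and $|Y\cap B_n|\geq(1-4\delta)N_n$ for all $n$.
\item[(e)] $|K|=\Delta^{300000}+N_{n_0}$, and each vertex of level $n_0$ has a colour that is used nowhere else.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Permutations.} For $d$ independent uniform permutations of a large set, the norm of their sum on the complement of the constants converges in probability to $2\sqrt{d-1}$ \cite{BoCo}. So uniform permutations satisfy (a) at a given level with probability at least $1/2$. Choose them uniformly subject to (a), independently for different levels.

Call $y\in B_n$ \emph{regular} if it satisfies the condition in (b). Exploring its ball exposes at most $\Delta^2n^{1/10}$ edges. Without the conditioning, each of these hits a vertex already found with probability $O(n^{1/10}/N_n)$. The exploration involves at most $200L_n+3$ levels, so the conditioning multiplies probabilities by at most $2^{200L_n+3}\leq8n^{1/5}$. Hence $y$ is irregular with probability at most $n^{-2}$.

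By Markov's inequality, more than $\delta N_n$ vertices of $B_n$ are irregular with probability at most $1/(\delta n^2)$. These bounds have sum less than one. Fix permutations for which this happens at no level.

\emph{Colours.} Give the vertices of level $n_0$ private colours. Colour all other vertices independently and uniformly with $K_0:=\Delta^{300000}$ further colours. For regular $y\neq y'$ of levels $n\leq n'$, say that $y'$ \emph{repeats} $y$ if (c) fails for this pair.

Consider reduced paths of length $L_n$ from $y$ and from $y'$ with the same sequence of signed indices. Both are simple, and they occupy different vertices at each time. Equality of their colours is impossible if one of them meets level $n_0$. Otherwise it imposes $L_n+1$ equations in which each vertex occurs at most twice, and so at least $L_n/2$ independent equations. Thus $y'$ repeats $y$ with probability at most
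$$\Delta^{L_n}K_0^{-L_n/2}\leq n^{-50}.$$
There are at most $n^{43}$ pairs with $y\in B_n$ and $n'\leq n^{10}$. So with probability at least $3/4$, no such pair gives a repetition.

Now fix $n'$, and condition on the colours of all levels up to $n'/2$. This fixes the words read from vertices of level $n<(n')^{1/10}$. The paths from $B_{n'}$ that are to be compared with them stay above level $n'/2$. So a regular $y'\in B_{n'}$ repeats one of these low vertices with conditional probability at most $\sum_{n\geq n_0}n^{-47}\leq\delta/2$. The event for $y'$ is independent of the events for all vertices at distance more than $2L_{n'}$, and there are at most $n'$ other vertices. By Chebyshev's inequality, more than $\delta N_{n'}$ vertices of $B_{n'}$ repeat a low vertex with probability at most $4/(\delta n')^2$. The sum over $n'$ is less than $1/4$.

Fix a colouring that avoids all these events. Let $Y'$ be the set of regular vertices that repeat no vertex. It satisfies (b) and (c), and it contains at least $(1-2\delta)N_n$ vertices of each $B_n$.

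\emph{Connectedness.} By (a), any subsets of $B_n$ and $B_{n'}$ of density at least $2\delta$ are joined by an edge of each type $\tau$ that runs between these levels. Consider the components of the graph on $Y'\times C$, and a fibre $(Y'\cap B_n)\times\{b\}$. Using the edges of type $1\in C$, we see that the fibre cannot be split, along components, into two parts of size at least $2\delta N_n$. Hence one component contains all but $2\delta N_n$ of its vertices. The edges of the other types join the large components of all the fibres. The resulting component is $C$-invariant, so it has the form $Y\times C$.
\end{proof}

\subsection{The code}

Let $V$ be the $\F_p$-vector space with basis $\epsilon_1,\epsilon_2,\dots$, and let $V_n$ be the span of the first $n$ basis vectors. Let $A:=\F_p^k$, where $k$ is minimal subject to
\begin{equation}
\label{sizeofA}
|A|^{1/r'}\geq|K|,\qquad|A|^\delta\geq8.
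\end{equation}
By Proposition \ref{tower}(e), $k=O(\log n_0)$. Put $M:=A\oplus\F_pz$, where $z$ is a new basis vector.

\begin{prop}
\label{code}
For all large $n_0$ there are linear maps $\phi_y:M\to V$, for $y\in B$, with the following properties for every $n$.
\begin{enumerate}
\item[(a)] If $y\in B_n$, then $\phi_y(A)\subseteq V_n$ and $\phi_y(z)\in\epsilon_{n+1}+V_n$.
\item[(b)] A non-zero functional on $V_n$ vanishes on $\phi_y(A)$ for at most $\delta N_n$ vertices $y\in B_n$.
\item[(c)] For every ball $U$ of radius $7L_n$ with centre in $B_n$, the map $\sum_{y\in U}\phi_y$ from $\bigoplus_{y\in U}M$ to $V$ is injective.
\end{enumerate}
\end{prop}

\begin{proof}
Choose the $\phi_y$ independently and uniformly subject to (a). Then (b) fails at level $n$ with probability at most $p^n2^{N_n}|A|^{-\delta N_n}\leq p^n4^{-N_n}$.

In (c) there are at most $(k+1)\Delta^{7L_n+1}\leq n/4$ vectors, each uniform in an affine space of dimension at least $3n/4$. They are dependent with probability at most $np^{-n/2}$, and there are $N_n$ balls. The sum of all these bounds over $n\geq n_0$ is less than one.
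\end{proof}

For a vertex $(y,b)$ of $T$ we put $\phi_{(y,b)}:=\omega(b)\phi_y$. By Proposition \ref{code}(b) and Proposition \ref{tower}(d), the images of these maps span $V$. By Proposition \ref{tower}(b), property (c) above also holds for balls in $T$.

\section{The group and its geometry}

\subsection{Sheets}

Let $\Gamma$ be the group defined by the $S$-labelled graph $T$. Let $X$ be its Cayley graph, with edges $v\to vt$ for $t\in S$ and base vertex $o=1$.

By Proposition \ref{tower}(c), the label preserving automorphisms of $T$ are exactly the elements of $C$, and a reduced piece starting at level $n$ is shorter than $L_n$. By Proposition \ref{tower}(b), a simple closed path through level $n$ is longer than $200L_n$. So $T$ satisfies $Gr'(1/200)$, and the facts of Subsection \ref{smallcanc} apply.

\begin{define}
A \emph{sheet} is the image $\Theta$ of a label preserving map $\iota:T\to X$. Such a \emph{parametrization} $\iota$ is determined by $\Theta$ up to the action of $C$. A vertex $v\in\Theta$ therefore has a level $n$ and a colour $a_\Theta(v)$ in $\Theta$. We write $L_\Theta(v):=L_n$.
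\end{define}

If two parametrizations send vertices with the same image in $Y$ to the same vertex of $X$, they define the same sheet. Hence Proposition \ref{tower}(c) gives:
\begin{equation}
\label{overlap}
\begin{gathered}
\text{a reduced path from $v$ in two distinct sheets $\Theta$ and $\Theta'$}\\
\text{is shorter than $\min(L_\Theta(v),L_{\Theta'}(v))$.}
\end{gathered}
\end{equation}

Fix a parametrization $\iota_0$ with $\iota_0(y_0,1)=o$ for some $y_0\in Y$. We regard $C$ as a subgroup of $\Gamma$ by means of the formula $c\cdot\iota_0(y,b)=\iota_0(y,cb)$. Sending each generator to its voltage defines a retraction $\Gamma\to C$.

Fix also a spanning tree of $X$ in which the path $[o,v]$ is a geodesic of $X$ for every $v$.

\begin{define}
For $v\in\Theta$, the \emph{depth} $\dep_\Theta(v)$ is the length of the longest terminal segment of $[o,v]$ that lies in $\Theta$. The vertex $v$ is
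\begin{itemize}
\item an \emph{entry} of $\Theta$ if $\dep_\Theta(v)=0$;
\item \emph{inner} in $\Theta$ if $\dep_\Theta(v)\geq L_\Theta(v)$;
\item \emph{deep} in $\Theta$ if $\dep_\Theta(v)\geq3L_\Theta(v)$, and \emph{shallow} otherwise.
\end{itemize}
\end{define}

\begin{prop}
\label{geometry}
\begin{enumerate}
\item A vertex of $X$ is inner in at most one sheet.
\item Every edge outside the spanning tree lies in a sheet in which both of its endpoints are deep.
\item If $v\neq w$ are entries of $\Theta$, then both are deep in one sheet $\Theta'\neq\Theta$, and they are joined by a path in $\Theta$ shorter than $L_\Theta(v)$.
\item The shallow vertices of $\Theta$ lie in one ball of $\Theta$, whose centre has some level $n$ and whose radius is $7L_n$.
\end{enumerate}
\end{prop}

\begin{proof}
Part (1) follows from \eqref{overlap}.

We prove (2) and (3) together. In case (2), let $\gamma$ be the edge, running from $v$ to $w$. In case (3), let $\gamma$ be a path in $\Theta$ from $v$ to $w$. Let $m$ be the last common vertex of $[o,v]$ and $[o,w]$, and let $\alpha$ and $\beta$ be the tree paths from $m$ to $v$ and $w$. Take a reduced diagram $D$ with boundary path $\alpha\gamma\beta^{-1}$, and map it to $X$. Each face then lies in a unique sheet.

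In case (3), choose $\gamma$ and $D$ so that $D$ has as few edges as possible. Then there is no spur in the interior of $\gamma$, since it could be removed. Also, no face with an edge on $\gamma$ lies in $\Theta$. Otherwise we could delete that edge and that face, and reroute $\gamma$ around the rest of the face.

The diagram has a face. If it did not, $\gamma$ would reduce to the tree path $\alpha^{-1}\beta$. In case (2) this is impossible because $\gamma$ is not a tree edge. In case (3) the tree path would lie in $\Theta$, although $v$ and $w$ are entries.

For the same reasons there is no spur at the corner between $\alpha$ and $\gamma$, or at the corner between $\gamma$ and $\beta^{-1}$, unless that corner is the base point $m$ of the boundary path. There is no spur in the interior of the geodesics $\alpha$ and $\beta$. At most one spur or shell has the base point at its tip or in the interior of its outer path. By (SC3), either $D$ is a single face $\Pi$, or it has a shell $\Pi$ whose outer path is a subpath of $\alpha\gamma\beta^{-1}$.

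In both cases this outer path is longer than $(1-\frac3{200})|\partial\Pi|$. Its part on $\gamma$ is a single edge or a piece, so it is shorter than $\frac1{200}|\partial\Pi|$. Its parts on $\alpha$ and on $\beta$ are geodesics, so each has length at most $\frac12|\partial\Pi|$. Hence each of these two parts is longer than $(\frac12-\frac4{200})|\partial\Pi|$, and the outer path contains all of $\gamma$.

Let $\Theta'$ be the sheet of $\Pi$. Since $|\partial\Pi|>200L_{\Theta'}(v)$, the vertex $v$ is deep in $\Theta'$. The same holds for $w$. In case (3), $\gamma$ is a reduced path in both $\Theta$ and $\Theta'$, so \eqref{overlap} bounds its length.

For (4), fix an entry $u$, say of level $n$. A shallow vertex $v$ is within distance $3L_\Theta(v)$ of some entry, and so within $3L_\Theta(v)+L_n$ of $u$. This forces the level of $v$ to be at most $2n$. Hence $L_\Theta(v)\leq2L_n$.
\end{proof}

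\subsection{The finite groups at the vertices}

We call an element of $\Gamma\times K$ a \emph{site}. A vertex $v$ of a sheet $\Theta$ determines the site $(v,a_\Theta(v))$, and we call these the sites of $\Theta$.

\begin{define}
Take one copy $M_x\supseteq A_x$ of $M\supseteq A$ for each site $x$. Let $W$ be the quotient of the free product of the $M_x$ by the following relations. For each parametrization $\iota$, the groups $M_{(\iota(y),a(y))}$, for $y\in T$, satisfy all relations that hold among their images in $V$ under the maps $\phi_y$. The group $\Gamma$ acts on $W$ by translating the sites, and we set
$$G:=W\rtimes\Gamma.$$
\end{define}

The group $G$ is finitely generated and retracts onto $C$. Each parametrization gives a homomorphism $\iota_*:V\to W$; we shall not need it to be injective. Conjugation by $c\in C$ sends $\iota_{0*}(\xi)$ to $\iota_{0*}(\omega(c)\xi)$ for $\xi\in V$. We write $\pi_x\in\C[W]$ for the average of the elements of $A_x$.

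\begin{prop}
\label{free}
Fix $w\in\Gamma$, $a'\in K$ and $i\in I$. For $a\in K$ put $x_a:=(wt_a,a)$, where either $t_a=(a',i,a)$ for all $a$, or $t_a=(a,i,a')^{-1}$ for all $a$. Then the groups $A_{x_a}$ embed in $W$ and generate their free product.
\end{prop}

\begin{proof}
By translation we may assume $w=o$. Let $H$ be the free product of copies $H_a$ of $A$, for $a\in K$. It suffices to construct a homomorphism $W\to H$ that maps each $A_{x_a}$ identically to $H_a$.

Say that a site is \emph{bound to} $\Theta$ if it is the site of a deep vertex of $\Theta$. By Proposition \ref{geometry}(1), a site is bound to at most one sheet. The sites $x_a$ are unbound. Map $M_{x_a}$ onto $H_a$ by the projection $M\to A$, and map the groups at all other unbound sites trivially.

Parametrize each sheet. By induction on the distance from $o$ to $\Theta$, we construct a homomorphism $h_\Theta:V\to H$ with image in a single factor. We map the groups at the sites bound to $\Theta$ by $h_\Theta\circ\phi_y$. We require that the same formula holds at the shallow vertices of $\Theta$. Then all relations of $W$ are satisfied.

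Suppose that the maps at the shallow sites of $\Theta$ are already defined and take values in one factor. That factor is an $\F_p$-vector space, so $h_\Theta$ exists by Proposition \ref{geometry}(4) and Proposition \ref{code}(c). It remains to verify this supposition. There are two cases.

\emph{Case 1: some shallow site of $\Theta$, at the vertex $v$, is bound to a sheet $\Theta'$.} Then $\Theta'\neq\Theta$, and \eqref{overlap} gives $\dep_\Theta(v)<L_{\Theta'}(v)$. Let $u$ be the entry of $\Theta$ at which the terminal segment of $[o,v]$ in $\Theta$ begins. Then
$$\dep_{\Theta'}(u)>2L_{\Theta'}(v)\geq L_{\Theta'}(u),$$
so $u$ is inner in $\Theta'$. By parts (1) and (3) of Proposition \ref{geometry}, every entry of $\Theta$ is inner in $\Theta'$, and $\Theta'$ does not depend on $v$.

A vertex of $\Theta$ nearest to $o$ is an entry. So $\Theta'$ is strictly nearer to $o$ than $\Theta$ is, and $\Theta$ has distance at least $2$ from $o$. In particular, no $x_a$ is a site of $\Theta$. The maps at the shallow sites of $\Theta$ are therefore defined, and they take values in the image of $h_{\Theta'}$.

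\emph{Case 2: all shallow sites of $\Theta$ are unbound.} We must show that at most one $x_a$ is a site of $\Theta$. Suppose that two of them are. By Proposition \ref{geometry}(2), all edges at $o$ are tree edges, so the two sites lie at distinct neighbours of $o$. The sheet $\Theta$ has an entry within distance one of $o$. That entry is deep in no sheet, so it is the only entry by Proposition \ref{geometry}(3).

At least one of the two neighbours is then not an entry, so its edge to $o$ lies in $\Theta$. Hence the entry is $o$, and both edges lie in $\Theta$. They have the same index and the same direction at $o$, which is impossible in $T$.
\end{proof}

\begin{cor}
\label{column}
In the situation of Proposition \ref{free}, for $r\leq s\leq r'$ and $\eta\in\ell^s(W)$,
$$\Big(\sum_{a\in K}\|\pi_{x_a}\eta\|^s\Big)^{1/s}\leq2\|\eta\|.$$
\end{cor}

\begin{proof}
Decomposing into cosets, we may replace $W$ by the free product $H$. Let $\eta_a$ be the restriction of $\eta$ to the reduced words that begin with a letter of $H_a$. The $\eta_a$ have disjoint supports. Each coset $H_ah$ contains just one word that does not begin with such a letter. Hence $\|\pi_{x_a}(\eta-\eta_a)\|\leq|A|^{-1/s'}\|\eta\|$. The left side is therefore at most $(1+|K||A|^{-1/r'})\|\eta\|$, and \eqref{sizeofA} applies.
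\end{proof}

\section{The shift along the tower}
\label{operatorsec}

The goal of this section is the following theorem.

\begin{theorem}
\label{core}
If $\delta$ is small enough, then $[e_\chi]=[e_1]$ in $K_0(\cA_r(G))$.
\end{theorem}

We first write down an exact partial isometry in a model. We then show that it is close to a matrix over $\C[G]$.

The algebra $M_K(\C[G])$ acts by left convolution on $\ell^s(G\times K)$. Write the elements of $G$ as $v^{-1}w$, with $v\in\Gamma$ and $w\in W$. Then this space becomes $\ell^s(\Gamma\times K;\ell^s(W))$, and operators become matrices over $\C[W]$ indexed by sites. For $w\in W$ and $\gamma\in\Gamma$, the element $E_{aa'}\otimes w\gamma$ has the entry $vwv^{-1}$ in position $((v,a),(v\gamma,a'))$.

For two such matrices we write $R\approx R'$ if
$$\|R-R'\|_s=O(\delta^{1/r'})\quad\text{for all }s\in[r,r'].$$
In this section, implied constants depend only on $C$ and $p$.

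\subsection{The model}

Fix a parametrization $\iota$ of each sheet. Let $\cI$ be the set of triples $\mathbf i=(\Theta,n,b)$, with $n\geq n_0$ and $b\in C$. Let $D_{\mathbf i}$ be the set of sites of the deep vertices of $\Theta$ in $\iota((Y\cap B_n)\times\{b\})$. By Proposition \ref{geometry}(1) these sets are disjoint. By Proposition \ref{geometry}(4) and Proposition \ref{tower}(d),
$$(1-5\delta)N_n\leq|D_{\mathbf i}|\leq N_n.$$

For an $\cI\times\cI$ matrix $R$ over $\C[W]$, define a matrix $\widehat R$ indexed by sites by
$$\widehat R(x,x'):=R(\mathbf i,\mathbf i')/|D_{\mathbf i'}|\qquad(x\in D_{\mathbf i},\ x'\in D_{\mathbf i'}).$$
Its other entries are zero. The map $R\mapsto\widehat R$ is linear and multiplicative on the matrices below. Each of them has boundedly many non-zero entries in each row and column, joining nearby levels, and the entries have bounded $\ell^1$-norm. So their images have norm $O(1)$ on every $\ell^s$.

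Let $q_{\Theta,n}\in\C[W]$ be the average of $\iota_*(\xi)$ over $\xi\in V_n$. These projections decrease with $n$. Define operators on functions $\eta:\cI\to\ell^2(W)$ by
\begin{align*}
(q\eta)(\Theta,n,b)&:=q_{\Theta,n}\,\eta(\Theta,n,b),\\
(c\eta)(\Theta,n,b)&:=\eta(\Theta,n,bc)\qquad(c\in C),\\
(u\eta)(\Theta,n,b)&:=\iota_*(\omega(b)\epsilon_{n+1})\,\eta(\Theta,n,b),\\
(\Sigma\eta)(\Theta,n,b)&:=q_{\Theta,n+1}\,\eta(\Theta,n+1,b).
\end{align*}
Let $q_0$ be the part of $q$ at level $n_0$, and put $\pi:=p^{-1}\sum_{j\in\F_p}u^j$. At level $n$, the projection $\pi q$ equals $q_{\Theta,n+1}$. Hence
\begin{equation}
\label{relations}
\Sigma\Sigma^*=\pi q,\qquad\Sigma^*\Sigma=q-q_0,\qquad\pi\Sigma=\Sigma.
\end{equation}
The group $C$ commutes with $q$, $q_0$, $\Sigma$ and $\pi$, and $cuc^{-1}=u^{\omega(c)}$.

The group $C/\ker\chi$ acts freely on the non-trivial characters of $\F_p$. So there is an element $\theta=\sum_j\theta_ju^j$ such that
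\begin{equation}
\label{theta}
c\theta c^{-1}=\chi(c)\theta,\qquad\theta^*\theta=1-\pi.
\end{equation}
Indeed, choose its Fourier transform to be zero at the trivial character, of modulus one elsewhere, and equivariant. Note that $e_\chi\theta=\theta e_1$ and $\theta\pi=0$.

\begin{lemma}
\label{model}
Put $Q:=(e_1+e_\chi)q$ and
$$x:=\Sigma^*e_1+\Sigma e_\chi+\theta e_1q.$$
Then $x^*x=Q-e_\chi q_0$ and $xx^*=Q-e_1q_0$.
\end{lemma}

\begin{proof}
By \eqref{relations} and \eqref{theta}, the three terms of $x$ are partial isometries. In order, their initial projections are
$$e_1\pi q,\qquad e_\chi(q-q_0),\qquad e_1(1-\pi)q,$$
and their final projections are
$$e_1(q-q_0),\qquad e_\chi\pi q,\qquad e_\chi(1-\pi)q.$$
In each line the projections are mutually orthogonal, and they have the stated sum.
\end{proof}

\subsection{Approximation in the group algebra}

For $\tau\in C\sqcup\{+\}$, define an element of $M_K(\C[G])$ by
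$$R_\tau:=\frac1d\sum_{i=1}^d\ \sum_{a,a'\in K}E_{aa'}\otimes\pi_{(1,a)}\,t_{a,\tau,i,a'}\,\pi_{(1,a')},$$
where $t_{a,\tau,i,a'}:=(a,(\tau,i),a')\in S$. Each edge $v\to v'$ of $X$ with this label contributes one entry to the matrix of $R_\tau$. The entry is $d^{-1}\pi_x\pi_{x'}$, in position $(x,x')=((v,a),(v',a'))$.

\begin{prop}
\label{approx}
We have $R_c\approx\widehat{cq}$ for $c\in C$. We also have $R_+\approx\widehat\Sigma$ and $R_+^*\approx\widehat{\Sigma^*}$.
\end{prop}

\begin{proof}
Split $R_\tau=R^{\rm deep}+R^{\rm tree}$. The first term comes from the edges that lie in a sheet in which both endpoints are deep. By Proposition \ref{geometry}(2), all remaining edges belong to the spanning tree.

\emph{The tree part.} Let $R_1$ consist of those entries of $R^{\rm tree}$ whose row belongs to the endpoint farther from $o$. Each row of $R_1$ has at most one non-zero entry. In a fixed column, the rows that can occur form $d$ families of the kind in Proposition \ref{free}, one for each $i$. Corollary \ref{column} gives
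$$\|R_1\eta\|^s\leq d^{-s}\cdot d\cdot2^s\|\eta\|^s,\qquad\text{so}\qquad\|R_1\|_s\leq2d^{-1/s'}.$$
The same argument applies to the adjoint of $R^{\rm tree}-R_1$ on $\ell^{s'}$. Thus $\|R^{\rm tree}\|_s\leq4d^{-1/r'}$, and $R^{\rm tree}\approx0$.

\emph{The deep part.} The matrix $R^{\rm deep}$ consists of blocks $D_{\mathbf i}\times D_{\mathbf i'}$. They are in the same positions as the entries of the model operator, with at most one block in each block row and block column. Let $n$ and $n'$ be the levels of one block, and identify $D_{\mathbf i}$ and $D_{\mathbf i'}$ with subsets of $B_n$ and $B_{n'}$.

The block equals $\Pi P_{n,\tau}\Pi'$. Here $\Pi$ is diagonal, with entries $\pi_x$ for $x\in D_{\mathbf i}$ and zero elsewhere, and $\Pi'$ is defined in the same way from $D_{\mathbf i'}$. Let $\Pi_0$ and $\Pi_0'$ be the diagonal matrices with $q_{\Theta,n}$ and $q_{\Theta,n'}$ in place of the $\pi_x$.

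Each $\pi_x-q_{\Theta,n}$ is a projection. Evaluating at the characters of $V_n$ and using Proposition \ref{code}(b), we get
$$\frac1{N_n}\sum_{x\in D_{\mathbf i}}(\pi_x-q_{\Theta,n})\leq\delta.$$
Hence $\|(\Pi-\Pi_0)J\|_2=O(\sqrt\delta)$, and likewise $\|J(\Pi'-\Pi_0')\|_2=O(\sqrt\delta)$. By Proposition \ref{tower}(a), the block is within $O(\sqrt\delta)$ of $\Pi_0J\Pi_0'$ on $\ell^2$.

The entries of $\Pi_0J\Pi_0'$ on $D_{\mathbf i}\times D_{\mathbf i'}$ are $q_{\Theta,n'}/N_{n'}$. They differ from those of the model block by a scalar factor $1+O(\delta)$. So the difference between $R^{\rm deep}$ and the model has norm $O(\sqrt\delta)$ on $\ell^2$. Both operators have norm $O(1)$ on $\ell^1$ and on $\ell^\infty$. By the Riesz--Thorin theorem, their difference has norm $O(\delta^{1/r'})$ on $\ell^s$ for $r\leq s\leq r'$.

The claim for $R_+^*$ follows by taking adjoints, since the blocks of $(\widehat\Sigma)^*$ and $\widehat{\Sigma^*}$ differ by scalar factors $1+O(\delta)$.
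\end{proof}

The element $\theta$ needs no approximation. Let $z_a\in W$ be the element $z$ of $M_{(1,a)}$, and put
$$Z:=\sum_{a\in K}E_{aa}\otimes\sum_j\theta_jz_a^j\in M_K(\C[G]).$$
At a site in $D_{(\Theta,n,b)}$, the element $z$ lies in $\iota_*(\omega(b)\epsilon_{n+1}+V_n)$, by Proposition \ref{code}(a). Therefore
\begin{equation}
\label{decode}
Z\,\widehat q=\widehat{\theta q},\qquad Z^*\,\widehat q=\widehat{\theta^*q}.
\end{equation}

It remains to treat the bottom level. Let $q_*\in\C[G]$ be the average of $\iota_{0*}(\xi)$ over $\xi\in V_{n_0}$. It commutes with $C$. Put $Y_0:=Y\cap B_{n_0}$. Let $U$ be the column vector over $\C[G]$ whose entry in position $a(y)$ is $|Y_0|^{-1/2}\iota_0(y,1)^{-1}$, for $y\in Y_0$, and whose other entries are zero. The colours $a(y)$ are distinct, so $U^*U=1$.

\begin{lemma}
\label{bottom}
For $\psi\in\{1,\chi\}$, the idempotent $f_\psi:=Ue_\psi q_*U^*\in M_K(\C[G])$ satisfies $f_\psi\approx\widehat{e_\psi q_0}$.
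\end{lemma}

\begin{proof}
By Proposition \ref{tower}(e), each site $(v,a(y))$ with $y\in Y_0$ belongs to exactly one sheet, and it has level $n_0$ there.

Let $c\in C$. The non-zero entries of $Ucq_*U^*$ are $\gamma q_*\gamma^{-1}/|Y_0|$, in the positions given by the vertices $\gamma\iota_0(y,1)$ and $\gamma\iota_0(y',c)$, for $\gamma\in\Gamma$ and $y,y'\in Y_0$. Replacing $\gamma$ by $\gamma b$, we see that in each sheet $\Theta$ they fill the blocks with rows $\iota(Y_0\times\{b\})$ and columns $\iota(Y_0\times\{bc\})$. Their value there is $q_{\Theta,n_0}/|Y_0|$.

This is the description of $\widehat{cq_0}$, except that all vertices of level $n_0$ are used, and not only the deep ones. The shallow vertices form a fraction $O(\delta)$. So the difference has norm $O(\sqrt\delta)$ on $\ell^2$, and norm $O(1)$ on $\ell^1$ and $\ell^\infty$. Interpolate, and sum over $c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{core}]
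Put $\mathbf e_\psi:=|C|^{-1}\sum_c\overline{\psi(c)}R_c$. By Proposition \ref{approx}, $\mathbf e_\psi\approx\widehat{e_\psi q}$. Define two elements of $M_K(\C[G])$ by
\begin{align*}
\mathbf a&:=1+(R_+^*-1+Z)\mathbf e_1+(R_+-1)\mathbf e_\chi,\\
\mathbf b&:=1+(R_+-1)\mathbf e_1+(R_+^*-1+Z^*)\mathbf e_\chi.
\end{align*}
By Proposition \ref{approx} and \eqref{decode},
$$\mathbf a\approx1+\widehat x-\widehat Q,\qquad\mathbf b\approx1+\widehat{x^*}-\widehat Q.$$
All these operators have norm $O(1)$.

By Lemma \ref{model}, $1+x-Q$ is a partial isometry from $1-e_\chi q_0$ to $1-e_1q_0$. Put
$$\mathbf a':=(1-f_1)\mathbf a(1-f_\chi),\qquad\mathbf b':=(1-f_\chi)\mathbf b(1-f_1).$$
Lemma \ref{bottom} gives
$$\mathbf b'\mathbf a'\approx1-f_\chi,\qquad\mathbf a'\mathbf b'\approx1-f_1.$$
For small $\delta$, both errors have norm less than one on $\ell^r$ and on $\ell^{r'}$. By the Neumann series, the two products are then invertible in the corresponding corners of $M_K(\cA_r(G))$. So $1-f_\chi$ and $1-f_1$ are equivalent idempotents. Since $U^*U=1$, we obtain
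$$[e_\chi q_*]=[f_\chi]=[f_1]=[e_1q_*].$$

Finally, $C/\ker\chi$ acts freely on the non-trivial characters of $V_{n_0}$. As in \eqref{theta}, there is an element $\theta_*\in\C[\iota_{0*}V_{n_0}]$ with $c\theta_*c^{-1}=\chi(c)\theta_*$ and $\theta_*^*\theta_*=1-q_*$. Then $\theta_*e_1$ is a partial isometry from $e_1(1-q_*)$ to $e_\chi(1-q_*)$. Adding the two equalities of classes gives $[e_\chi]=[e_1]$.
\end{proof}

\begin{remark}
In the trivial representation every $\pi_x$ equals one, so Corollary \ref{column} has no analogue there. The forest then makes a large contribution, as it must, because the trivial representation separates $e_1$ from $e_\chi$.
\end{remark}

\section{The strong Novikov property}

\subsection{Finite subgroups}

\begin{theorem}
\label{finite}
Every finite group $F$ is a retract of a countable group $G$ such that, for all $r\in(1,2]$, the map $R(F)\to K_0(\cA_r(G))$ vanishes on the virtual representations of dimension zero. The same then holds for $F^s(G)$ with $1<s<\infty$, and for $C^*_{\ell^q}(G)$ with $2\leq q<\infty$. If only one value of $r$ is required, $G$ can be taken finitely generated.
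\end{theorem}

\begin{proof}
For each subgroup $C\subseteq F$, each non-trivial homomorphism $\chi:C\to U(1)$ and each $j\geq1$, take the group of Theorem \ref{core} with $r=1+1/j$. Amalgamate all these groups with $F$, each along its subgroup $C$. The resulting group $G$ contains all of them. It retracts onto $F$, because each of them retracts onto its $C$.

By Brauer's theorem in dimension zero \cite[Proposition 1.5]{De}, the virtual representations of $F$ of dimension zero are generated by the elements $\mathrm{Ind}_C^F(\chi-1)$. Such an element maps to $[e_\chi]-[e_1]$, which vanishes in $K_0(\cA_{1+1/j}(G))$ for every $j$. The other completions are reached by Lemma \ref{completions}. For a single $r$, one value of $j$ suffices, and the amalgam is then finitely generated.
\end{proof}

\begin{cor}
\label{consequences}
Let $F\neq1$, and let $G$ be as in Theorem \ref{finite}. In (2)--(4) it is enough to require $r=2$.
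\begin{enumerate}
\item For every countable group $G'\supseteq G$ and every $q\in[2,\infty)$, the assembly map $K_0^{G'}(\underline EG')\to K_0(C^*_{\ell^q}(G'))$ is not rationally injective.
\item Let $g\in F$ have order $m$, and put $p_g:=m^{-1}\sum_jg^j$. Then $m[p_g]=[1]$ in $K_0(\Cr(G))$.
\item Let $\C[G]\subseteq\cA\subseteq\Cr(G)$ be a subalgebra whose matrix algebras are closed under holomorphic functional calculus. Then every trace on $\cA$ restricts on $\C[F]$ to a multiple of the canonical trace.
\item If $g\in F$ has order $m$, there is a unitary $u\in\Cr(G*\Z)$ with $ugu^*=e^{2\pi i/m}g$.
\end{enumerate}
\end{cor}

\begin{proof}
(1) Take a non-trivial character $\chi$ of a cyclic subgroup of $F$. The class $1-\chi$ defines an element of $K_0^{G'}(\underline EG')$, and this element assembles to zero. Its maximal assembly is $[e_1]-[e_\chi]$, which the trivial representation sends to $1$. So the element has infinite order.

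(2) The $m$ spectral projections of $g$ have the same class, and their sum is $1$.

(3) We have $K_0(\cA)=K_0(\Cr(G))$. So the value of a trace on the class of a representation of $F$ is proportional to its dimension.

(4) The algebra $\Cr(G*\Z)$ has stable rank one \cite{DHR}, so projections in it with the same class are equivalent. Add up partial isometries that permute the spectral projections of $g$ cyclically.
\end{proof}

\begin{remark}
Theorem 2.3 of \cite{WY} makes two statements about the maximal algebra. For $g\neq1$, no non-zero multiple of $[p_g]$ lies in the image of assembly for free actions. For elements of different orders, the two classes $[p_g]$ are linearly independent. The remark following that theorem leaves the reduced versions open. Part (2) refutes both of them; for the second take $F=\Z/6$.

Part (3) shows that the method of extending cocycles, used in \cite{CM,DG}, can fail already in degree zero. Neither the augmentation nor the delocalized trace of any $g\in F\setminus\{1\}$ extends to such an algebra $\cA$.
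\end{remark}

\subsection{The universal part}
\label{universalsec}

\begin{theorem}
\label{universal}
Every countable group $\Gamma$ admits an embedding $\iota:\Gamma\to G$ into a countable group such that $\iota_*:\cK_*(\Gamma)\to\cK_*(G)$ is injective and $\ker(\mu\circ\iota_*)=\ker\lambda$.
\end{theorem}

\begin{proof}
We use the following consequence of \eqref{chern} twice. If $Q'$ is torsion-free and acyclic, then the inclusion $H\to H\times Q'$ and the projection $H\times Q'\to H$ induce inverse isomorphisms on $\cK_*$, for every group $H$.

\emph{Step 1: the summand of the identity.} Let $Z$ be the weak product of the Eilenberg--MacLane spaces $K(H_n(\Gamma;\Q),n)$, for $n\geq1$. The tautological cohomology classes give a map $B\Gamma\to Z$ that is injective on homology. Under the Pontryagin product, $H_*(Z)$ is the free graded commutative algebra on the spherical classes. The image of $H_*(\Gamma)\cap\ker\lambda$ lies in the span of the products $\zeta_1\cdots\zeta_k$ of rational spherical classes with $\deg\zeta_1\geq2$.

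For each of these countably many products, put $n_j:=\deg\zeta_j$ and consider the group
$$G_{\rm inj}\times\Z^{n_1-2}\times\Z^{n_2}\times\dots\times\Z^{n_k}.$$
Map $BG_{\rm inj}\times T^{n_1-2}$ to $Z$ by the cohomology class that is $\zeta_1$ times the product of $c$ with the orientation class of $T^{n_1-2}$. Here $c$ is the class in Theorem \ref{openai}. For $j\geq2$, map $T^{n_j}$ to $Z$ through the sphere $\zeta_j$. Multiply these maps in $Z$.

The resulting map sends the class $i_*[T^2]\times[T^{n_1-2}]\times\dots\times[T^{n_k}]$ to $\zeta_1\cdots\zeta_k$. By Theorem \ref{openai} and compatibility with products, this class has zero assembly.

Let $P$ be the free product of $\Gamma$ and all these groups, and let $f:BP\to Z$ be the combined map. Apply Theorem \ref{kt} to $BP$, to a simplicial mapping cylinder of $f$, and to the cone on $BP$. We obtain torsion-free groups $Q\subseteq Q_Z$ and $Q\subseteq Q'$, with $Q'$ acyclic. We also obtain a homomorphism $\rho:Q\to P$ that is an isomorphism on homology. Under it, the map $H_*(Q)\to H_*(Q_Z)$ is identified with $f_*$. Embed $Q$ in $P\times Q'$ by $y\mapsto(\rho(y),y)$, and put
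$$G_1:=(P\times Q')*_QQ_Z.$$
By the Mayer--Vietoris sequence, the kernel of $\cK_*(P)\to\cK_*(G_1)$ is $\ker f_*\subseteq H_*(P)$.

Since $\Gamma$ is a retract of $P$, and $f_*$ is injective on $H_*(\Gamma)$, the map $\cK_*(\Gamma)\to\cK_*(G_1)$ is injective. Moreover, each class in $H_*(\Gamma)\cap\ker\lambda$ becomes a linear combination of the torus classes above. So its assembly in $G_1$ vanishes.

\emph{Step 2: the other summands.} Let $\gamma$ run through representatives of the non-trivial conjugacy classes of finite order in $\Gamma$, and put $C_\gamma:=\langle\gamma\rangle$. Theorem \ref{kt} gives torsion-free groups $Q_\gamma\subseteq Q_\gamma'$, with $Q_\gamma'$ acyclic, and homomorphisms $\rho_\gamma:Q_\gamma\to Z_\Gamma(\gamma)$ that are isomorphisms on homology. Embed
$$C_\gamma\times Q_\gamma\to G_2:=G_1\times\bigoplus_\gamma Q'_\gamma,\qquad(c,y)\mapsto(c\rho_\gamma(y),y).$$
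The image of $\delta_\gamma\otimes H_*(Q_\gamma)$ in $\cK_*(G_2)\cong\cK_*(G_1)$ is the image of the summand of $\gamma$ in $\cK_*(\Gamma)$.

Let $G_\gamma\supseteq C_\gamma$ be the group given by Theorem \ref{finite}. Form $G$ by amalgamating $G_2$ with each $G_\gamma\times Q_\gamma$ along $C_\gamma\times Q_\gamma$. Then $G$ retracts onto $G_2$, and hence onto $G_1$. So $\iota_*$ is injective.

The element $\delta_\gamma$ has dimension zero, so it vanishes in $K_0(\Cr(G_\gamma))\otimes\C$. By compatibility with products, $\mu\circ\iota_*$ vanishes on the summand of $\gamma$. Together with Step 1, this gives $\ker\lambda\subseteq\ker(\mu\circ\iota_*)$.

\emph{Step 3: the reverse inclusion.} Suppose that $\mu(\iota_*x)=0$, and let $x_1$ be the component of $x$ in $H_*(\Gamma)$. By Step 2, $\mu(\iota_*x_1)=0$. Proposition \ref{lusztig} then gives $\lambda(\iota_*x_1)=0$. The map $H_1(\Gamma)\to H_1(G)$ is injective, and so are its exterior powers. Hence $\lambda(x)=\lambda(x_1)=0$.
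\end{proof}

\begin{cor}
\label{rankone}
Every countable group embeds in a countable group $G$ for which the image of $\mu:\cK_*(G)\to K_*(\Cr(G))\otimes\C$ is the line spanned by $[1]$.
\end{cor}

\begin{proof}
Alternate Theorem \ref{universal} with embeddings into countable perfect groups, and let $G$ be the union. Every class in $\cK_*(G)$ comes from a perfect stage. At that stage, $\lambda$ is the projection onto $H_0$. At the next stage, the assembly of the class is therefore a multiple of $[1]$.
\end{proof}

\end{document}
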